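\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\NL}{\mathcal{N}}
\newcommand{\jap}{\langle x\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\div}{\operatorname{div}}

\title{Non-uniqueness for a point vortex in a weakly inhomogeneous incompressible viscous fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a homogeneous planar viscous fluid, the Oseen vortex is the only solution issued from a Dirac mass of vorticity, whatever its circulation $\alpha$. We prove that this fails for density-dependent fluids, without external force and for densities uniformly close to a constant. For every large $\alpha$, a radial density of oscillation $O(1/\alpha)$, constant outside an arbitrarily small disc, gives rise to a continuum of strong solutions whose vorticity is bounded in $L^1$. The order $1/\alpha$ is optimal in the class of perturbations where these solutions are built.
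\end{abstract}

\section*{Introduction}

We study the density-dependent incompressible Navier-Stokes equations in the plane, with viscosity one:
\begin{equation}\label{INS}
\partial_t\rho+u\cdot\nabla\rho=0,\qquad
\rho\,(\partial_tu+u\cdot\nabla u)+\nabla p=\Delta u,\qquad \div u=0 .
\end{equation}
The velocity $u$ is recovered from the vorticity $\omega=\partial_1u_2-\partial_2u_1$ by the Biot-Savart law. Weak solutions of finite energy are treated in \cite{Lions}. Uniqueness does not require a continuous density \cite{DM}. It is now known for any initial velocity in $L^2$ and any density bounded above and away from zero \cite{HSWZ,Skondric}.

Flows with non-zero circulation have infinite energy. When $\rho\equiv1$, their theory is organized around the Oseen vortices
\[
u=\alpha\,\Omega^G(t,|x|)\,x^\perp,\qquad \Omega^G(t,r)=\frac{1-e^{-r^2/4t}}{2\pi r^2},
\]
where $|\alpha|$ is the Reynolds number. They attract all solutions with integrable vorticity \cite{GW}. They are also the only solutions with $\omega\in C((0,T];L^1\cap L^\infty)$, bounded in $L^1$, and initial vorticity $\alpha\delta_0$ \cite{GW,GGL}. This second fact is the key to uniqueness for arbitrary finite measures \cite{GG}.

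Rodrigues \cite{Rodrigues} asked whether Oseen vortices keep this role when the fluid is weakly inhomogeneous. He proved that, for every $\alpha$, they are asymptotically stable under small, regular and localized perturbations of vorticity and density. We show here that their uniqueness property does not survive, however weak the inhomogeneity.

We use polar coordinates $(r,\theta)$ and set $y=\log r$, $D=r\partial_r=\partial_y$. By reflection we may assume $\alpha>0$. A density $\rho_0$ is called \emph{admissible} if it is radial and $C^2$ away from the origin, if $D\rho_0$ and $D^2\rho_0$ are bounded, and if
\[
\varepsilon:=\|\rho_0-1\|_\infty\le\tfrac12 .
\]
A \emph{solution on $(0,T]$ issued from $(\rho_0,\alpha\delta_0)$} is a solution of \eqref{INS} with bounded density such that
\begin{itemize}
\item $\omega\in C((0,T];L^1\cap L^\infty)$ and $\sup_t\|\omega(t)\|_1<\infty$;
\item on each $(\tau,T)\times\RR^2$ with $\tau>0$, we have $u,\nabla u\in L^\infty$ and $\partial_tu,\nabla^2u,\nabla p\in L^6$;
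\item as $t\to0$, $\|\rho(t)-\rho_0\|_\infty\to0$ and $\omega(t)\rightharpoonup\alpha\delta_0$.
\end{itemize}
For each admissible density there is a radial solution $(\rho_0,\bar u)$, with vorticity $\bar\omega$, which replaces the Oseen vortex (Proposition~\ref{radial}). Recall also that \eqref{INS} is invariant under the scaling
\begin{equation}\label{scaling}
(\rho,u)\mapsto\big(\rho(\ell^2t,\ell x),\,\ell u(\ell^2t,\ell x)\big),\qquad \ell>0 .
\end{equation}

Our perturbations will be \emph{symmetric}, that is, equivariant under the rotation of angle $2\pi/m$. Here $m\ge2$ is an absolute integer, fixed in Section~\ref{complex}. For $T\le1$ and $Q_T=(0,T)\times\RR^2$, let $\F^{k,p}(T)$ be the space of symmetric fields with finite norm
\[
\|\jap^kf\|_{L^2(Q_T)}+\|f\|_{L^p(Q_T)},\qquad \jap=(1+|x|^2)^{1/2}.
\]
Let $\X^{k,p}(T)$ be the space of symmetric divergence-free fields $v$ with $v(0)=0$, normed by the sum of the above norms of $v$, $\nabla v$, $\nabla^2v$ and $\partial_tv$. We measure the rate of vanishing at $t=0$ by
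\[
\|v\|_{\X^{k,p}_\gamma}=\sup_{0<T\le1}T^{-\gamma}\|v\|_{\X^{k,p}(T)},
\]
and define $\F^{k,p}_\gamma$ likewise. The exponents are omitted when $(k,p)=(\frac32,6)$.

Our main result is the following.

\begin{theorem}\label{main}
There exist positive constants $A$, $N$, $c$, $\alpha_0$ with the following property. Let $\alpha\ge\alpha_0$, and let $\rho_0$ be an admissible density such that $\|\rho_0-1\|_\infty\le A/\alpha$ and
\[
\rho_0(x)=1+\frac A\alpha\cos(N\log|x|)\qquad\text{near the origin.}
\]
Then, for any $T>0$, there exist $a_0>0$ and solutions $(\rho^a,u^a)_{|a|\le a_0}$ on $(0,T]$, all issued from $(\rho_0,\alpha\delta_0)$, such that
\begin{enumerate}
\item $u^0=\bar u$, and on every interval $(0,\tau)$ the $u^a$ are pairwise distinct and, for $a\ne0$, not rotation invariant;
\item $\|\rho^a(t)-\rho_0\|_\infty+\|(u^a-\bar u)(t)\|_{L^2\cap W^{1,\infty}}+\|(\omega^a-\bar\omega)(t)\|_1=O(t^{c\sqrt\alpha})$.
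\end{enumerate}
\end{theorem}

For $T=1$ the proof gives $u^a-\bar u\in\X_{c\sqrt\alpha}$. Such a branching cannot occur if the constant in front of $1/\alpha$ is small.

\begin{theorem}\label{threshold}
There exist absolute constants $A_0,\sigma_0>0$ with the following property. Let $\alpha\ge1$ and let $\rho_0$ be admissible with $|\rho_0-1|+|D\rho_0|\le A_0/\alpha$. If $(\rho,u)$ is a solution on $(0,1]$ issued from $(\rho_0,\alpha\delta_0)$ and $u-\bar u\in\X_{\sigma_0}$, then $(\rho,u)=(\rho_0,\bar u)$ for small times.
\end{theorem}

Some comments are in order.

\begin{enumerate}
\item Theorem~\ref{main} holds within the class where uniqueness is known for $\rho\equiv1$. The density may be smooth away from the origin and equal to one outside any given disc centred there. It is discontinuous at the vortex, and we make no claim about continuous densities.

\item The initial velocity belongs to $L^{2,\infty}$. Thus the uniqueness theory for bounded densities does not extend from $L^2$ to $L^{2,\infty}$, nor to vorticities which are finite measures.

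\item Suppose the formula for $\rho_0$ holds in the whole plane, so that the data are invariant under \eqref{scaling} for $\ell=e^{2\pi/N}$. Rescalings of $(\rho^a,u^a)$, $a\neq0$, are then arbitrarily close to the radial solution at time one, and their vorticity later reaches a fixed $L^1$ distance from all radial functions. So the radial solution is also unstable in large time. This is consistent with \cite{Rodrigues}, where the inhomogeneity is regular and localized.

\item Theorem~\ref{threshold} concerns radial densities and symmetric perturbations which vanish at a power rate. It is not an unconditional uniqueness statement.

\item Deriving non-uniqueness from an instability in similarity variables is an idea of Jia and \v Sver\'ak \cite{JS}. It was carried out with a force by Vishik \cite{Vishik} and by Albritton, Bru\'e and Colombo \cite{ABC}. For the unforced homogeneous equations, see \cite{HWY,CIJP,HQSZ} in dimension three, and the numerical evidence of \cite{AGKR} in dimension two. Binz and Coiculescu \cite{BC} show that, in the homogeneous planar case, the method of \cite{ABC} without force leads only to the Oseen vortex, which is stable. For the density-dependent system, Li \cite{Li} builds non-unique weak solutions in dimension three by convex integration, with densities in $L^p$, $p$ close to one. We know of no earlier non-uniqueness result for \eqref{INS} with a bounded density and a finite measure as initial vorticity.
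\end{enumerate}

The physical cause is centrifugal buoyancy. Vortices with a heavy core undergo a Rayleigh-Taylor instability \cite{JFC,SFMJ}. However, a single unstable ring amplifies a disturbance by a finite factor only, so the disturbance has to be passed on through infinitely many rings, which rotate at different speeds. We use a collective mode of many thin rings. It is a rotating analogue of the instability of a sinusoidally stratified fluid at rest found by Batchelor and Nitsche \cite{BN}.

The proof has three steps. First we continue the linearized equations to complex times, where differential rotation becomes a damping. Next we let $N$ and $\alpha$ tend to infinity, using oscillating test functions as in homogenization theory \cite{Allaire}. The limit system is autonomous, and a complex dilation, in the spirit of \cite{AC}, shows that it has an unstable eigenvalue. Finally we build nonlinear solutions by a fixed point argument, in which the density is handled along trajectories.

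Section~1 contains estimates on the radial solution and on the Stokes system. Section~2 deals with the density equation, and Section~3 with the linearized equations. The two theorems are proved in Section~4.

\section{Preliminaries}

\subsection{The radial solution}

Let $\Sigma=\{t\ne0:|\arg t|<\pi/3\}$. For $t\in\Sigma$ we set
\[
\xi=\frac r{\sqrt{|t|}},\qquad \Phi=\frac{\xi^2}{(1+\xi^2)^2}.
\]
To an angular velocity $\Omega$ we associate $U=8\pi t\,\Omega$ and $U_1=8\pi t^2\partial_t\Omega$. For the Oseen vortex, $U^G=h(r^2/4t)$ with $h(w)=(1-e^{-w})/w$.

\begin{prop}\label{radial}
Let $\rho_0$ be admissible. There is a function $\Omega(t,r)$, holomorphic in $t\in\Sigma$, such that $\rho_0$ and $\bar u=\alpha\Omega x^\perp$ form a solution issued from $(\rho_0,\alpha\delta_0)$. The following holds with absolute constants $c_0,C_0>0$.
\begin{enumerate}
\item For $t\in\Sigma$,
\begin{equation}\label{Ubounds}
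(1+\xi^2)|U|+e^{c_0\xi^2}|U_1|\le C_0,\qquad |DU|+|D^2U|\le C_0\Phi .
\end{equation}
\item For $t=|t|e^{-i\vartheta}$ with $0<\vartheta\le\pi/4$,
\begin{gather}
|U-U^G|\le C_0\varepsilon,\qquad |D(U-U^G)|\le C_0\varepsilon\Phi,\label{Uclose}\\
c_0\Phi-C_0\varepsilon\le-\vartheta^{-1}\Im U\le C_0(\Phi+\varepsilon).\label{Usign}
\end{gather}
\item The map $\rho_0\mapsto\bar u$ commutes with \eqref{scaling}. If admissible densities converge pointwise to an admissible density, then $\Omega$, $\partial_t\Omega$ and $D\Omega$ converge pointwise to the corresponding functions.
\end{enumerate}
\end{prop}

\begin{proof}
With $\nabla\bar p=\rho_0\alpha^2\Omega^2x$, system \eqref{INS} reduces to $\rho_0\partial_t\Omega=\partial_r^2\Omega+\frac3r\partial_r\Omega$, a radial heat equation in $\RR^4$. Consider $H=-\rho_0^{-1}\Delta$ on $L^2(\RR^4,\rho_0dx)$. Its quadratic form is $\int|\nabla f|^2$ and $\frac12\le\rho_0\le\frac32$. Hence $\|e^{-tH}\|_{L^1\to L^\infty}\le Ct^{-2}$ and the Davies-Gaffney estimate holds, with absolute constants. By \cite{CS}, these two properties imply that the kernel of $e^{-tH}$ satisfies
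\[
|p_t(x,x')|\le C|t|^{-2}e^{-c|x-x'|^2/|t|},\qquad t\in\Sigma .
\]
The kernel is continuous by elliptic regularity. Set $k(t,|x|)=p_t(x,0)$ and, integrating along rays,
\[
\Omega(t,r)=2\pi\int_t^\infty k(t',r)\,dt'=\frac1{2\pi r^2}-2\pi\int_0^tk(t',r)\,dt' .
\]
The two expressions agree because $\int_0^\infty k\,dt=(4\pi^2r^2)^{-1}$ is the Green function of $-\Delta$. Then $\Omega$ solves the heat equation, and
\begin{equation}\label{DOmega}
D\Omega=-\frac{2\pi}{r^2}\int_0^r\rho_0k\,r'^3dr',\qquad D^2\Omega=-2D\Omega-2\pi r^2\rho_0k .
\end{equation}
This gives \eqref{Ubounds}. For real $t$, the vorticity $\bar\omega=2\pi\alpha\int_r^\infty\rho_0k\,r'dr'$ has integral $\alpha$ and is bounded by $C\alpha t^{-1}e^{-cr^2/t}$. So $(\rho_0,\bar u)$ is a solution in our sense.

Let $\tilde\Omega,\tilde k$ correspond to another density $\tilde\rho_0$. The difference $\Omega-\tilde\Omega$ is $O(|t|)$ in $L^1(\RR^4)$, and Duhamel's formula gives
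\[
(\Omega-\tilde\Omega)(t)=2\pi\int_0^te^{-(t-t')H}\big[(1-\tilde\rho_0/\rho_0)\,\tilde k(t')\big]dt' .
\]
Dominated convergence, Vitali's theorem and \eqref{DOmega} yield the convergence in part 3. The scaling property is clear from the construction.

With $\tilde\rho_0=1$, convolving the Gaussian bounds gives $|U-U^G|\le C\varepsilon e^{-c\xi^2}$ in $\Sigma$. By Cauchy's inequalities, $t\partial_t(U-U^G)$ obeys a similar bound for $|\arg t|\le\pi/4$. Together with \eqref{DOmega}, this proves \eqref{Uclose}. As $U-U^G$ is real for real $t$, we also get $|\Im(U-U^G)|\le C\varepsilon\vartheta$. Finally
\[
-\Im U^G=\int_0^1e^{-s\xi^2\cos\vartheta/4}\sin\big(s\xi^2\sin\vartheta/4\big)\,ds>0 .
\]
After division by $\vartheta$, this extends to a continuous positive function of $\xi>0$ and $\vartheta\in[0,\pi/4]$. Moreover $-\Im U^G$ is equivalent to $\xi^2\sin\vartheta/8$ as $\xi\to0$ and to $4\xi^{-2}\sin\vartheta$ as $\xi\to\infty$, uniformly in $\vartheta$. Thus \eqref{Usign} follows.
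\end{proof}

We denote by $\bar a=\partial_t\bar u+\bar u\cdot\nabla\bar u=\alpha\,\partial_t\Omega\,x^\perp-\alpha^2\Omega^2x$ the acceleration. For real $t$, with $C$ depending on $\alpha$,
\begin{equation}\label{ubar}
|\bar u|^2+|\nabla\bar u|\le\frac C{t+r^2},\qquad |\bar a|\le\frac{Cr}{(t+r^2)^2}.
\end{equation}

\subsection{Stokes estimates}

We use the maximal $L^p$ regularity of the heat equation and the parabolic Sobolev embeddings \cite{LSU}. The latter give, uniformly in $T\le1$,
\begin{equation}\label{embed}
\begin{gathered}
\|(v,\nabla v)\|_{L^4(Q_T)}\le C\|v\|_{\X^{0,2}(T)},\qquad
\|(v,\nabla v)\|_{L^6(Q_T)}\le C\|v\|_{\X^{3/4,4}(T)},\\
\|(v,\nabla v)\|_{C([0,T];L^1\cap L^\infty)}\le C\|v\|_{\X(T)} .
\end{gathered}
\end{equation}
For the $L^1$ bound, note that $\jap^{3/2}v\in C([0,T];H^1)$ and $\jap^{-3/2}\in L^2$.

\begin{prop}\label{stokes}
There are absolute constants $\varepsilon_0,C>0$ such that the following holds for $\varepsilon\le\varepsilon_0$, $T\le1$ and $(k,p)\in\{(0,2),(\frac34,4),(\frac32,6)\}$. For $f\in\F^{k,p}(T)$, the finite energy solution of
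\[
\rho_0\partial_tv-\Delta v+\nabla q=f,\qquad \div v=0,\qquad v(0)=0
\]
satisfies $\|v\|_{\X^{k,p}(T)}+\|\nabla q\|_{\F^{k,p}(T)}\le C\|f\|_{\F^{k,p}(T)}$.
\end{prop}

\begin{proof}
The Leray projector $\mathbf P$ is bounded on $L^2$ and $L^p$. Let us check that, on symmetric fields, it is bounded on $L^2(r^{2k}dx)$. Expand the polar components of $f$ in modes $e^{in\theta}$, $n\in m\mathbf Z$. For $n=0$ we have $\mathbf Pf=f_\theta e_\theta$. For $n\ne0$, write $f-\mathbf Pf=\nabla\phi$, so that
\[
(D^2-n^2)\phi=D(rf_r)+in\,rf_\theta .
\]
Thus $r\nabla\phi$ is obtained from $rf$ by the identity and by convolutions in $y$ with kernels bounded by $|n|e^{-|n||y|}$. These are uniformly bounded on $L^2(e^{2ky}dy)$, since $k\le\frac32$ and $|n|\ge2$.

Maximal regularity for the heat equation holds with the weight $\jap^k$, because conjugation by this weight only adds lower order terms with bounded coefficients. We may therefore solve $\partial_tv-\Delta v=\mathbf P(f-(\rho_0-1)\partial_tv)$ by a Neumann series.
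\end{proof}

\section{Density equation}

Let $v\in\X_\sigma$ with $\sigma\ge1$. We denote by $\rho_0+B[v]$ the density transported by $\bar u+v$ from $\rho_0$. Its linear approximation involves the radial displacement $\eta[v]$, defined by
\[
\partial_t\eta+\alpha\Omega\,\partial_\theta\eta=v_r,\qquad \eta(0)=0 .
\]
The remainder is $Q[v]=B[v]+(D\rho_0)\,\eta[v]/r$.

\begin{prop}\label{density}
Let $\rho_0$ be admissible. For $v,\tilde v$ in a bounded subset of $\X_\sigma$, and with norms taken in that space,
\begin{align*}
\|(B[v]-B[\tilde v])(t)\|_\infty&\le Ct^\sigma\|v-\tilde v\|,\\
\|(Q[v]-Q[\tilde v])(t)\|_\infty&\le Ct^{2\sigma}(\|v\|+\|\tilde v\|)\|v-\tilde v\| .
\end{align*}
\end{prop}

\begin{proof}
In the variables $(y,\theta)$, the field $\bar u+v$ reads $(W_1,\alpha\Omega+W_2)$, where $W=(v_r,v_\theta)/r$. Symmetry forces $v(t,0)=0$. Hence $|W|+|\nabla_{y,\theta}W|\le Ct^\sigma\|v\|$ by \eqref{embed}. Also $|D\Omega|\le C/t$.

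Let $(Y,\Theta)(t')$, $0<t'\le t$, be the trajectory which reaches $(y,\theta)$ at time $t$. For $v=0$ it has the form $(y,\bar\Theta(t'))$. Set
\[
I[v]=\int_0^tW_1(t',Y,\Theta)\,dt',\qquad I_1[v]=\int_0^tW_1(t',y,\bar\Theta)\,dt' .
\]
The velocity is Lipschitz for positive times, so the density is constant along trajectories. Viewing $\rho_0$ as a function of $y$, we get
\[
B[v]=\rho_0(y-I[v])-\rho_0(y),\qquad \eta[v]=rI_1[v].
\]

For two fields, $e(t')=|Y-\tilde Y|+t'|\Theta-\tilde\Theta|$ satisfies $-e'\le Ce+Ct^\sigma\|v-\tilde v\|$ and $e(t)=0$. Hence $e\le Ct^\sigma\|v-\tilde v\|$, and $I[v]-I[\tilde v]$ obeys the same bound. Next, $(I-I_1)[v]-(I-I_1)[\tilde v]$ is the time integral of
\[
(W_1-\tilde W_1)(Y,\Theta)-(W_1-\tilde W_1)(y,\bar\Theta)+\tilde W_1(Y,\Theta)-\tilde W_1(\tilde Y,\tilde\Theta).
\]
By the bound on $e$ for the pairs $(v,0)$ and $(v,\tilde v)$, this integrand is at most $Ct'^{\sigma-1}t^\sigma(\|v\|+\|\tilde v\|)\|v-\tilde v\|$. Taylor's formula for $\rho_0$ concludes the proof.
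\end{proof}

\section{Linearized equations}

This section is devoted to the linear system for $Z=(\eta,v)$
\begin{equation}\label{lin}
\left\{\begin{aligned}
&\partial_t\eta+\alpha\Omega\,\partial_\theta\eta=v_r,\qquad \div v=0,\\
&\rho_0(\partial_tv+\bar u\cdot\nabla v+v\cdot\nabla\bar u)+\nabla q-\Delta v=(D\rho_0)\,\eta\,\bar a/r+f .
\end{aligned}\right.
\end{equation}
The unknowns are symmetric, $\rho_0$ is admissible, and $f=0$ unless otherwise stated.

\subsection{Energy estimate}

We use the scale invariant norm
\[
|Z|_t^2=\int\rho_0|v|^2dx+t^{-2}\int|\eta|^2dx .
\]
For positive times the coefficients are bounded, so \eqref{lin} is well posed in the class $Z\in C_tL^2$, $\nabla v\in L^2_tL^2$. Using \eqref{ubar}, the identity $\bar u\cdot\nabla\rho_0=0$ and Young's inequality, we find
\begin{equation}\label{energy}
\frac d{dt}|Z|_t^2+2\|\nabla v\|_2^2\le\frac{\|v\|_2^2}t+C\int\frac{|v|^2}{t+r^2}\,dx+2\|f\|_2\|v\|_2 ,
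\end{equation}
where $C$ depends on $\alpha$ and $\|D\rho_0\|_\infty$. The terms in $\eta$ have been absorbed by the derivative of the factor $t^{-2}$. In particular, for $f=0$ and some $L>0$,
\begin{equation}\label{garding0}
\frac d{dt}|Z|_t^2\le\frac4t|Z|_t^2+\frac Ct\int_{|x|\le L\sqrt t}|v|^2dx .
\end{equation}
We say that $\rho_0$ satisfies $(G_\gamma)$ if there is $C$ such that all solutions with $f=0$ obey
\[
|Z(t)|_t\le C(t/t')^\gamma|Z(t')|_{t'},\qquad 0<t'\le t\le1 .
\]
By \eqref{energy}, this is true for some $\gamma$.

\begin{prop}\label{green}
Assume $\varepsilon\le\varepsilon_0$, and let $\gamma>6$ and $f\in\F_\gamma$.
\begin{enumerate}
\item If $Z$ solves \eqref{lin} on $(0,1]$ and $|Z(t)|_t\le Mt^\gamma$, then $\eta=\eta[v]$ and $\|v\|_{\X_{\gamma-6}}\le C(M+\|f\|_{\F_\gamma})$.
\item If $(G_{\gamma_0})$ holds for some $\gamma_0<\gamma$, there is exactly one solution with $|Z(t)|_t=O(t^\gamma)$. Its velocity $v=\mathcal Gf$ satisfies $\|\mathcal Gf\|_{\X_{\gamma-6}}\le C\|f\|_{\F_\gamma}$.
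\end{enumerate}
\end{prop}

\begin{proof}
1. Since $Z(t)\to0$ in $L^2$, we have $\eta=\eta[v]$. This is a time integral of copies of $v_r$ rotated on each circle. Hence each $\F^{k,p}(T)$ norm of $\eta$ is at most that of $v$. By \eqref{ubar}, $v$ solves the system of Proposition~\ref{stokes} with right-hand side $f+f_1$, where
\[
|f_1|\le Ct^{-2}\jap^{-1}(|\nabla v|+|v|+|\eta|).
\]
Summing over dyadic time intervals shows that multiplication by $t^{-2}$ maps $\F^{k,p}_{\gamma'}$ to $\F^{k,p}_{\gamma'-2}$ when $\gamma'>2$. With \eqref{energy}, it also gives $\|\nabla v\|_{L^2(Q_T)}\le C(M+\|f\|_{\F_\gamma})T^\gamma$. Three applications of Proposition~\ref{stokes} and \eqref{embed} now bound $v$ successively in $\X^{0,2}_{\gamma-2}$, $\X^{3/4,4}_{\gamma-4}$ and $\X_{\gamma-6}$.

2. Duhamel's integral from $t=0$ converges, because
\[
\int_0^t(t/t')^{\gamma_0}\|f(t')\|_2\,dt'\le Ct^\gamma\|f\|_{\F_\gamma}.
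\]
Uniqueness follows by letting $t'\to0$ in $(G_{\gamma_0})$.
\end{proof}

\begin{lemma}\label{compact}
Let $\rho_0^j$ and $\rho_0$ be admissible, with $(\rho_0^j,D\rho_0^j)\to(\rho_0,D\rho_0)$ pointwise and boundedly. Let $\gamma>2$. Let $Z_j$ solve \eqref{lin} for $\rho^j_0$ on $[t_j',T_j]$, where $t'_j\to0$ and $T_j\to T\in(0,\infty]$. Assume that $|Z_j(t)|_t\le t^\gamma$, with equality at times $t_j\to t_*\in(0,\infty)$. Then a subsequence converges weakly to a non-zero solution for $\rho_0$ on $(0,T)$, with $|Z(t)|_t\le Ct^\gamma$.
\end{lemma}

\begin{proof}
Locally in time, $v_j$ is bounded in $L^\infty L^2\cap L^2H^1$. For divergence-free test fields $\varphi$, the functions $\int\rho_0^jv_j\cdot\varphi$ are equicontinuous, and a similar statement holds for $\eta_j$. So a subsequence of $Z_j(t)$ converges weakly for each $t$. Thanks to the $L^2H^1$ bound, $v_j$ converges strongly in $L^2_{loc}$. The limit solves \eqref{lin} by part 3 of Proposition~\ref{radial}. Finally, \eqref{garding0} gives
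\[
t_j^{2\gamma-4}\le\tau^{2\gamma-4}+C_\tau\int_\tau^{t_j}\!\!\int_{|x|\le L\sqrt t}|v_j|^2 .
\]
Taking $\tau<t_*$ shows that the limit is not zero.
\end{proof}

\subsection{Complex times}\label{complex}

System \eqref{lin} preserves each \emph{mode} $n$, that is, the space where $\eta$, $v_r$ and $v_\theta$ are proportional to $e^{in\theta}$. On that space
\begin{equation}\label{polar}
\bar u\cdot\nabla v+v\cdot\nabla\bar u=\alpha\big(in\Omega v+2\Omega v^\perp+(D\Omega)v_re_\theta\big).
\end{equation}

\begin{lemma}\label{holo}
On a fixed mode, the Cauchy problem for \eqref{lin} with data at $t_0\in\Sigma$ has a solution which is holomorphic in $\{t\in\Sigma:\Re t>\Re t_0\}$. If $t_1$ lies in this set or equals $t_0$, and if $|t_2|=2|t_1|$ and $|\arg t_1|,|\arg t_2|\le\pi/4$, then
\[
|Z(t_2)|_{|t_2|}\le C(n,\alpha,\rho_0)\,|Z(t_1)|_{|t_1|}.
\]
\end{lemma}

\begin{proof}
By \eqref{polar}, the system has the form $\partial_tZ+\mathcal AZ=\mathcal B(t)Z$. Here $\mathcal A$ vanishes on $\eta$ and acts on $v$ as the Stokes operator of $L^2(\rho_0dx)$, so it is self-adjoint and non-negative. The operator $\mathcal B(t)$ is holomorphic, and bounded by $C/|t|$ for the norm $|\cdot|_{|t|}$. The Picard iterates of Duhamel's formula along the segment $[t_0,t]$ are holomorphic and converge locally uniformly. Since $\Re t_2>\Re t_1$, Gronwall's lemma on $[t_1,t_2]$ gives the bound.
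\end{proof}

Thus, on each mode, a power-law growth bound on the real axis is equivalent to the same bound on any ray with $|\arg t|\le\pi/4$.

Let $n$ be a positive multiple of $m$, and let $K\ge1$. We set
\[
\vartheta=\frac{\pi m}{4n},\quad t=e^{s/K-i\vartheta},\quad R=\frac\alpha{8\pi},\quad
V=\frac RK(U-1),\quad F=\frac RK\Phi,\quad \delta=\frac{\varepsilon R}K .
\]
We introduce stream functions $\psi(s,y)$ and $\chi(s,y)$ by
\[
v=e^{-inRs/K}\,\nabla^\perp(\psi e^{in\theta}),\qquad
\eta=-\frac{in\,t}{Kr}\,e^{-inRs/K}\chi e^{in\theta}.
\]
From now on, integrals of such functions are taken over $y\in\RR$. We write
\begin{gather*}
P=n^2-D^2,\qquad |\psi|_*^2=|D\psi|^2+n^2|\psi|^2,\qquad \|\psi\|_*^2=\int|\psi|_*^2,\\
\langle\psi,\varphi\rangle_w=\int w\,(D\psi D\bar\varphi+n^2\psi\bar\varphi),\qquad
[\psi]^2=\frac1K\int\xi^{-2}|P\psi|^2 .
\end{gather*}
The norm $|Z|_{|t|}$ is equivalent to $\|\psi\|_*+nK^{-1}\|\chi\|_2$. We test the momentum equation with $\nabla^\perp(\varphi e^{in\theta})$, use \eqref{polar} and multiply by $t/K$. Then \eqref{lin} becomes
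\begin{gather}
\partial_s\chi+(inV+K^{-1})\chi=\psi,\label{chi}\\
\langle\partial_s\psi,\varphi\rangle_{\rho_0}+\mathfrak a(\psi,\varphi)
+\frac{e^{-i\vartheta}}K\int\xi^{-2}P\psi\,P\bar\varphi=\mathfrak b(\chi,\varphi),\label{psi}
\end{gather}
where
\begin{align*}
\mathfrak a(\psi,\varphi)&=in\langle\psi,\varphi\rangle_{\rho_0V}
-2in\int\Big(\rho_0V+\frac RK(\rho_0-1)\Big)D(\psi\bar\varphi)
-in\int\rho_0(DV)\psi D\bar\varphi,\\
\mathfrak b(\chi,\varphi)&=-K^{-2}\int(D\rho_0)\,\chi\,\big(n^2R^2U^2\bar\varphi+inR\,U_1D\bar\varphi\big).
\end{align*}
In the second term of $\mathfrak a$ we have used $\int D(\psi\bar\varphi)=0$.

We now fix $m\ge2$ such that $\pi mc_0/4\ge3C_0+1$. Then \eqref{Ubounds} and \eqref{Usign} give, with an absolute constant $C$,
\begin{equation}\label{damping}
-n\Im V-2|\Im V|-|DV|\ge F-C\delta .
\end{equation}
Take $\varphi=\psi$ in \eqref{psi}. The term containing $\rho_0-1$ is purely imaginary, and $2n|\psi||D\psi|\le|\psi|_*^2$. Hence
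\begin{equation}\label{Epsi}
\frac12\partial_s\langle\psi,\psi\rangle_{\rho_0}+\frac12\int F|\psi|_*^2+\frac12[\psi]^2\le|\mathfrak b(\chi,\psi)|+C\delta\|\psi\|_*^2 .
\end{equation}
The term in $F$ is the gain from complex times.

\subsection{The limit operator}

Let $n=m$, $\kappa=e^{-i\pi/4}$ and $z=e^{2y}$. Let $\mu>0$ be the minimum of
\[
\int|D\Psi|^2+\Big(m^2+\frac{8z}{1+z}\Big)|\Psi|^2
\quad\text{subject to}\quad\int\frac{z}{(1+z)^3}|\Psi|^2=1,\quad\Psi\in H^1(\RR).
\]
It is attained, since the last weight tends to zero at both ends. For $d>0$ and $\Re\lambda>0$ we define $\T_d(\lambda):H^1(\RR)\to H^{-1}(\RR)$ by
\[
\T_d(\lambda)=P+\frac{8m\kappa z}{\tilde\lambda}-\frac{m\mu\,d}{\tilde\lambda^3(\tilde\lambda+\kappa d/z)},
\qquad\tilde\lambda=\lambda+m\kappa z .
\]

\begin{prop}\label{spectral}
There exist $d>0$, $\lambda_0\in(\frac14,\frac12)$ and $\lambda_*$ with $\Re\lambda_*>\frac12$ such that $\T_d(\lambda_*)$ has a non-trivial kernel, and $\T_d(\lambda)$ is invertible whenever $\Re\lambda=\lambda_0$.
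\end{prop}

\begin{proof}
We have $|\tilde\lambda|\ge\Re\lambda+mz/\sqrt2$ and $|\tilde\lambda+\kappa d/z|\ge d/(\sqrt2z)$. So the last potential is bounded by $Cz(\Re\lambda+z)^{-3}$, uniformly in $d$. Consequently, as $d\to\infty$, $\T_d(\lambda)$ converges in norm, locally uniformly in $\lambda$, to
\[
\T_\infty(\lambda)=P+\frac{8m\kappa z}{\tilde\lambda}-\frac{m\mu z}{\kappa\tilde\lambda^3}.
\]
For $d\le\infty$, the operator $\T_d(\lambda)$ is holomorphic in $\lambda$ and is a compact perturbation of the isomorphism $P+8\cdot\mathbf 1_{z>1}$. It is coercive for large real $\lambda$, because then $\Re(\kappa z/\tilde\lambda)\ge0$. By the analytic Fredholm theorem it is invertible outside a discrete set.

Let us show that $\T_\infty(\bar\kappa)$ is not injective. A minimizer $\Psi$, viewed as a function of $\zeta=z>0$, solves
\[
-4(\zeta\partial_\zeta)^2\Psi+\Big(m^2+\frac{8\zeta}{1+\zeta}-\frac{\mu\zeta}{(1+\zeta)^3}\Big)\Psi=0 .
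\]
It therefore extends holomorphically to $\mathbf C\setminus(-\infty,0]$. The points $0$ and $\infty$ are regular singular points, with exponents $\pm m/2$ and $\pm\frac12\sqrt{m^2+8}$. Being bounded on $\RR^+$, $\Psi$ is the decaying Frobenius solution at each of them. Hence it decays like a power at both ends of every ray of the slit plane. For $\lambda=\bar\kappa$ and $\zeta=m\kappa z/\lambda=-imz$, the above equation is exactly $\T_\infty(\bar\kappa)\Psi=0$. So $\Psi(-imz)$ belongs to the kernel.

Choose a small closed disc centred at $\bar\kappa$, contained in $\{\Re\lambda>\frac12\}$, on whose boundary $\T_\infty$ is invertible. Suppose that $\T_d$ were invertible in the whole disc for arbitrarily large $d$. The maximum principle would bound $\T_d(\bar\kappa)^{-1}$ uniformly, and $\T_\infty(\bar\kappa)$ would be injective. This contradiction provides $d$ and $\lambda_*$. It remains to choose $\lambda_0$ outside a countable set.
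\end{proof}

\subsection{Estimate for compactness}

We fix $d$, $\lambda_0$, $\lambda_*$ as above and put $g=(2d\mu/m^3)^{1/2}$. For large $N$ and $\alpha\ge N^3$ we choose
\begin{equation}\label{choice}
K=N\sqrt{\frac R{8d}},\qquad
\varepsilon=\frac{gK^2}{R^2}=\frac{\pi gN^2}{d\,\alpha},\qquad
\rho^\sharp=1+\varepsilon\cos Ny .
\end{equation}
Until the end of this section $\rho_0=\rho^\sharp$ and $n=m$, so that $e^{-i\vartheta}=\kappa$. The symbol $o(1)$ refers to $N\to\infty$, uniformly in $\alpha\ge N^3$. The quantities $\varepsilon$, $\delta$, $1/K$, $K/R$, $N/R$ and $R/K^2$ are all $o(1)$. We now let
\[
z=\frac{R\,\xi^2}{8K}=\frac R{8K}\,e^{2y-s/K}.
\]
With this notation,
\begin{gather}
\frac1{K\xi^2}=\frac d{N^2z},\qquad |U^2|+|D(U^2)|\le\frac C{(1+\xi^2)^2}=\frac{CF}{8z},\label{rel}\\
\mathfrak b(\chi,\varphi)=m^2g\int\cos(Ny)\,D(U^2\chi\bar\varphi)+o(1)\|\chi\|_*\|\varphi\|_* .\label{bform}
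\end{gather}

\begin{prop}\label{garding}
Let $\beta=1/40$ and $E=\langle\psi,\psi\rangle_{\rho_0}+\beta^2\|\chi\|_*^2+\beta[\chi]^2$. There are constants $C,L$ such that, for large $N$ and $\alpha\ge N^3$, any solution of \eqref{chi}--\eqref{psi} with $\chi(0)=0$ and $\psi(0)\in C_c^\infty$ satisfies
\begin{equation}\label{Eineq}
\frac{dE}{ds}\le\frac14E+C\int_{1/2L\le z\le2L}\big(|\chi|^2+|\psi|^2\big).
\end{equation}
\end{prop}

\begin{proof}
The velocity is continuous with values in $H^1(\RR^2)$, so $[\psi]$ is locally bounded. Integrating \eqref{chi} shows that $E$ is finite. Applying $D$ to \eqref{chi} and using \eqref{damping}, we get
\begin{equation}\label{Echi}
\tfrac12\partial_s\|\chi\|_*^2+\int F|\chi|_*^2\le\|\psi\|_*\|\chi\|_*+o(1)E .
\end{equation}
Next we apply $P$. The commutator is bounded by $CF|\chi|_*$, and $F/(K\xi^2)\le R/K^2$. So \eqref{damping} and Young's inequality give
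\begin{equation}\label{Echi2}
\tfrac12\partial_s[\chi]^2\le[\psi][\chi]+o(1)E .
\end{equation}
Note that $\beta^2\|\psi\|_*\|\chi\|_*\le\beta E$ and $\beta[\psi][\chi]\le\frac14[\psi]^2+\beta E$. Combining \eqref{Epsi}, \eqref{Echi} and \eqref{Echi2} yields
\[
\tfrac12E'+\int F\big(\tfrac12|\psi|_*^2+\beta^2|\chi|_*^2\big)+\tfrac14[\psi]^2\le(2\beta+o(1))E+|J|,
\]
where $J=m^2g\int\cos(Ny)D(U^2\chi\bar\psi)$. We split $J=J_-+J_0+J_+$ with a smooth partition of unity in $\log z$. Its three functions are supported in $\{z\le1/L\}$, $\{1/2L\le z\le2L\}$ and $\{z\ge L\}$, and their derivatives are bounded independently of $L$.
\begin{itemize}
\item In the outer region we use the damping. By \eqref{rel}, for large $L$,
\[
|J_+|\le\frac CL\int F|\chi|_*|\psi|_*\le\int F\big(\tfrac12|\psi|_*^2+\beta^2|\chi|_*^2\big).
\]
\item In the inner region we use viscosity. Writing $\cos Ny=N^{-1}D\sin Ny$ and integrating by parts, we find
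\begin{align*}
|J_-|&\le o(1)E+\frac CN\int_{z\le1/L}\big(|P\chi||\psi|+|\chi||P\psi|\big)\\
&\le o(1)E+CL^{-1/2}\big([\chi]\|\psi\|_*+\|\chi\|_*[\psi]\big).
\end{align*}
For large $L$ this is at most $(\beta+o(1))E+\frac14[\psi]^2$.
\item In the middle region, each term of $D(U^2\chi\bar\psi)$ contains $\chi$ or $\bar\psi$ without derivative. Thus $|J_0|\le\beta E+C\int_{1/2L\le z\le2L}(|\chi|^2+|\psi|^2)$.
\end{itemize}
Since $2(4\beta+o(1))\le\frac14$ for large $N$, this proves \eqref{Eineq}.
\end{proof}

\subsection{Growth rate}

Let $\Lambda$ be the infimum of the $\gamma$ for which $\rho^\sharp$ satisfies $(G_\gamma)$. For this density, \eqref{lin} is invariant under the scaling
\begin{equation}\label{linscale}
(\eta,v)\mapsto(\ell^{-1}\eta,\ell v)(\ell^2t,\ell x),\qquad\ell=e^{2\pi/N}.
\end{equation}
So the restriction $t\le1$ in $(G_\gamma)$ may be dropped.

\begin{prop}\label{growth}
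There is $N_0$ such that $\Lambda\ge K/4$ whenever $N\ge N_0$ and $\alpha\ge N^3$.
\end{prop}

\begin{proof}
Assume on the contrary that $\Lambda<K/4$ along a sequence $N_j\to\infty$, $\alpha_j\ge N_j^3$. We extract subsequences without further notice.

\textbf{Step 1: normalization.} Let $0\neq\psi_*\in\ker\T_d(\lambda_*)$. Since $P$ is injective on $L^2$, we can choose $\psi^0\in C_c^\infty(\RR)$ with
\begin{equation}\label{nonorth}
\int\frac{\psi_*\,P\psi^0}{\lambda_*+m\kappa e^{2y}}\ne0 .
\end{equation}
Translate $y$ so that $z=e^{2y}$ at $s=0$. Let $(\chi_j,\psi_j)$ solve \eqref{chi}--\eqref{psi} with data $(0,\psi^0)$, and let $E_j$ be its energy. By our assumption and Lemma~\ref{holo}, $\|\chi_j\|_2+\|\psi_j\|_2\le C_je^{s/4}$. By \eqref{Eineq}, $e^{-2\lambda_0s}E_j(s)$ then tends to zero as $s\to\infty$. It attains its maximum $M_j^2$ at some $s_j\ge0$.

If $M_j$ is bounded, we extend the solutions by zero to $s<0$. If $M_j\to\infty$, then $s_j\to\infty$, because $E_j'\le CE_j$. In that case we translate $s$ by $s_j$, translate $y$ so that again $z=e^{2y}$ at $s=0$, and multiply the solution by a constant, to obtain
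\begin{equation}\label{normal}
E_j(0)=1,\qquad E_j(s)\le e^{2\lambda_0s}\quad\text{for }s\ge-s_j .
\end{equation}
Translations change only the phase of $\cos Ny$ and $\sin Ny$. This plays no role, and we do not display it.

\textbf{Step 2: limit system.} In both cases we have weak-$*$ limits, locally in time,
\[
(\chi_j,\psi_j)\rightharpoonup(\chi,\psi)\ \text{ in }L^\infty H^1,\qquad
2\cos(Ny)(D\chi_j,D\psi_j)\rightharpoonup(\chi_{\rm f},\psi_{\rm f})\ \text{ in }L^\infty L^2 .
\]
All the limits are $O(e^{\lambda_0s})$ in these norms. For $\varphi\in C_c^\infty(\RR)$, the functions $\langle\psi_j,\varphi\rangle_{\rho_0}$ and $\int\chi_j\bar\varphi$ are locally equi-Lipschitz after the initial time. As $\rho_0\to1$ uniformly, $\psi_j(s)$ and $\chi_j(s)$ converge weakly in $H^1$ for each $s$. Hence $\chi_j$ and $\psi_j$ converge strongly in $L^2_{loc}(\RR_s\times\RR_y)$.

Recall that $h(w)=1-w/2+O(w^2)$. By \eqref{Uclose} we have, locally uniformly and with $z=e^{2y}$ in the limit,
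\[
imV\to m\kappa z,\qquad imDV\to2m\kappa z,\qquad U\to1,\qquad DU\to0 .
\]
We claim that, in the sense of distributions on $\RR_s\times\RR_y$,
\begin{equation}\label{limit}
\left\{\begin{aligned}
&(\partial_s+m\kappa z)\chi=\psi,\qquad(\partial_s+m\kappa z)\chi_{\rm f}=\psi_{\rm f},\\
&(\partial_s+m\kappa z)P\psi+8m\kappa z\psi=\tfrac12m^2g\,\chi_{\rm f}+S,\\
&(\partial_s+m\kappa z+\kappa d/z)\psi_{\rm f}=m^2g\,\chi .
\end{aligned}\right.
\end{equation}
Here $S=\delta_0(s)P\psi^0$ if $M_j$ is bounded, and $S=0$ otherwise.

The first line follows from \eqref{chi} and from its derivative multiplied by $2\cos Ny$. For the second, use a fixed test function $\varphi(s,y)$ in \eqref{psi}. By \eqref{rel}, the viscous term equals $\kappa d\langle\psi_j,N^{-2}z^{-1}P\varphi\rangle_1$, and it tends to zero. The form $\mathfrak a$ tends to
\[
m\kappa\int z\big(D\psi D\bar\varphi+m^2\psi\bar\varphi-2D(\psi\bar\varphi)-2\psi D\bar\varphi\big)
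=m\kappa\int z\,(P\psi+8\psi)\bar\varphi ,
\]
and $\mathfrak b$ tends to $\frac12m^2g\int\chi_{\rm f}\bar\varphi$ by \eqref{bform}. These limits are understood after integration in $s$.

For the third line, use the test functions $\varphi_j=2N^{-1}\sin(Ny)\varphi$. Then $\varphi_j$ and $D\varphi_j-2\cos(Ny)\varphi$ tend to zero uniformly, and $N^{-2}P\varphi_j-\varphi_j\to0$ in $H^1$. The time derivative, the first term of $\mathfrak a$ and the viscous term produce the three terms on the left. The other terms of $\mathfrak a$ vanish in the limit, because $\psi_j$ converges strongly and $\cos Ny\rightharpoonup0$. So does the contribution of the initial data. Finally $\mathfrak b$ tends to $m^2g\int\chi\bar\varphi$, because $2\cos^2Ny\rightharpoonup1$. This proves \eqref{limit}.

\textbf{Step 3: bounded $M_j$.} The Laplace transforms in $s$ converge for $\Re\lambda>\lambda_0$. Eliminating $\hat\chi$, $\hat\psi_{\rm f}$ and $\hat\chi_{\rm f}$, and using $m^4g^2/2=m\mu d$, we obtain
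\[
\T_d(\lambda)\hat\psi(\lambda)=\tilde\lambda^{-1}P\psi^0,\qquad\hat\psi(\lambda)\in H^1 .
\]
The operator $\T_d(\lambda)$ is symmetric for the bilinear pairing. Taking $\lambda=\lambda_*$ and pairing with $\psi_*$ contradicts \eqref{nonorth}.

\textbf{Step 4: unbounded $M_j$.} From \eqref{Eineq} and \eqref{normal},
\[
1\le e^{1/4-2\lambda_0}+C\int_{-1}^0\int_{1/2L\le z\le2L}\big(|\chi_j|^2+|\psi_j|^2\big)\,ds .
\]
Hence $(\chi,\psi)\ne0$. Multiply the four unknowns by $e^{-\lambda_0s}$. They become bounded on $\RR$, and we may take their Fourier transforms in $s$ as tempered distributions. This replaces $\partial_s$ by $\lambda\in\lambda_0+i\RR$. The functions $\tilde\lambda$ and $\tilde\lambda+\kappa d/z$ are smooth and do not vanish, so the same elimination gives $\T_d(\lambda)\hat\psi=0$. Now $\hat\psi$ is a distribution with values in $H^1$, and $\T_d(\lambda)$ is a smooth family of isomorphisms along that line. Thus $\psi=0$, and then $\chi=0$. This is again a contradiction.
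\end{proof}

\section{Main results}

For $v\in\X_\sigma$, the pair $(\rho_0+B[v],\bar u+v)$ solves \eqref{INS} if and only if $(\eta[v],v)$ solves \eqref{lin} with $f=\NL[v]$, where
\[
\NL[v]=-Q[v]\,\bar a-B[v]\,(\partial_tv+\bar u\cdot\nabla v+v\cdot\nabla\bar u)-(\rho_0+B[v])\,v\cdot\nabla v .
\]
By \eqref{ubar}, $|\bar a|\le Ct^{-3/2}\jap^{-3}$ for $t\le1$, and $\jap^{3/2}\jap^{-3}\in L^2$. So Proposition~\ref{density} and \eqref{embed} give, on bounded subsets of $\X_\sigma$ with $\sigma\ge2$,
\begin{equation}\label{quad}
\|\NL[v]-\NL[\tilde v]\|_{\F_{2\sigma-2}}\le C\big(\|v\|_{\X_\sigma}+\|\tilde v\|_{\X_\sigma}\big)\|v-\tilde v\|_{\X_\sigma}.
\end{equation}

\subsection{Non-uniqueness}

We first turn the growth rate into a linear solution which emerges from zero.

\begin{prop}\label{ancient}
Assume $\Lambda>3$, and let $\rho_0$ be an admissible density equal to $\rho^\sharp$ near the origin. Then $\rho_0$ satisfies $(G_{\Lambda+1})$, and \eqref{lin} has a non-zero real solution $Z^\flat$ on $(0,1]$ with $|Z^\flat(t)|_t\le Ct^{\Lambda-1}$.
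\end{prop}

\begin{proof}
Consider first the density $\rho^\sharp$. Let $\mathcal M$ be the evolution from time $1$ to time $\ell^2$, followed by the scaling \eqref{linscale}. By \eqref{garding0},
\[
|\mathcal MZ|_1\le\ell^4|Z|_1+C\|v\|_{L^2((1,\ell^2)\times\{|x|\le L\ell\})} .
\]
As in the proof of Lemma~\ref{compact}, the restriction of $v$ appearing here depends compactly on $Z$. Hence $\mathcal M-\zeta$ is semi-Fredholm for $|\zeta|>\ell^4$. Its index is zero, since it is invertible for large $\zeta$, and the spectrum of $\mathcal M$ is discrete in that region. Choose $\gamma_1\in(\Lambda-1,\Lambda)$ such that the circle $|\zeta|=\ell^{2\gamma_1}$ contains no spectrum. By spectral splitting, $\mathcal M$ has no non-zero orbit $(Z_k)_{k\in\mathbf Z}$ with $|Z_k|_1\le C\ell^{2\gamma_1k}$. Therefore, for $\rho^\sharp$:
\begin{itemize}
\item[(i)] any solution on $(0,\infty)$ with $|Z|_t\le Ct^{\gamma_1}$ is zero;
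\item[(ii)] any solution on $(0,T)$ with $|Z|_t\le Ct^{\Lambda+1}$ is zero, by definition of $\Lambda$.
\end{itemize}

We turn to $\rho_0$. The densities $\rho_0(\ell^{-k}\cdot)$ coincide with $\rho^\sharp$ on larger and larger discs as $k\to\infty$. Suppose that the bound $(G_\gamma)$ fails on an interval $(0,T]$. Then there are solutions on intervals $[t',T]$ for which $t^{-\gamma}|Z(t)|_t$ is maximal at a time $t''$ with $t''/t'$ arbitrarily large. Indeed, by \eqref{energy}, growth is bounded as long as this ratio is bounded.

If $(G_{\Lambda+1})$ failed on $(0,1]$, it would fail on every $(0,1/j]$, again by \eqref{energy}. We would get solutions with $t''_j\to0$ and $t''_j/t'_j\to\infty$. Rescale them by powers of $\ell$ so that $t''_j\in[1,\ell^2]$, and normalize them. Lemma~\ref{compact} then contradicts (ii).

On the other hand, $(G_{\gamma_1})$ fails for $\rho_0$. Otherwise it would hold uniformly for the densities $\rho_0(\ell^{-k}\cdot)$. Passing to the weak limit with fixed data, it would hold for $\rho^\sharp$, whereas $\gamma_1<\Lambda$. We thus get solutions on $[t'_j,1]$, with maximum points $t''_j$ and $t''_j/t'_j\to\infty$. If $t''_j\to0$ along a subsequence, rescaling and Lemma~\ref{compact} contradict (i). So $t''_j$ stays away from zero, and Lemma~\ref{compact}, applied without rescaling, gives a non-zero solution bounded by $Ct^{\gamma_1}$. We take its real or imaginary part.
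\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $N=N_0$ and $A=\pi gN^2/d$. By \eqref{choice} and Proposition~\ref{growth}, $\Lambda\ge2c\sqrt\alpha$ for some absolute $c>0$, as soon as $\alpha\ge N^3$. Choose $\alpha_0\ge N^3$ so large that $A/\alpha_0\le\varepsilon_0$ and $2c\sqrt{\alpha_0}\ge30$. The assumptions on $\rho_0$ are invariant under dilation by powers of $\ell$, so we may take $T=1$.

Let $\sigma=\Lambda-7\ge c\sqrt\alpha$. By Propositions~\ref{ancient} and \ref{green}, the velocity $v^\flat$ of $Z^\flat$ belongs to $\X_\sigma$. Since $2\sigma-2>\Lambda+1$, the operator $\mathcal G$ maps $\F_{2\sigma-2}$ to $\X_{2\sigma-8}\subset\X_\sigma$. By \eqref{quad}, for small $|a|$, the equation
\[
v=a\,v^\flat+\mathcal G\NL[v]
\]
is solved by contraction in a small ball of $\X_\sigma$. Call $v^a$ its solution and set
\[
\rho^a=\rho_0+B[v^a],\qquad u^a=\bar u+v^a .
\]
This pair solves \eqref{INS}, and $v^0=0$. Part 2 of the theorem follows from \eqref{embed} and Proposition~\ref{density}. Together with Proposition~\ref{radial} and $v^a\in\X_\sigma$, it shows that $(\rho^a,u^a)$ is a solution issued from $(\rho_0,\alpha\delta_0)$.

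Suppose that $v^a=v^{a'}$ on $(0,\tau)$ with $a\ne a'$. Then $v^\flat$ coincides there with an element of $\X_{2\sigma-8}$, so $|Z^\flat(t)|_t=O(t^{2\sigma-8})$. As $2\sigma-8=2\Lambda-22>\Lambda+1$, property $(G_{\Lambda+1})$ forces $Z^\flat=0$, which is false.

Finally, suppose that $v^a$ is rotation invariant on $(0,\tau)$. Then $v^a_r=0$, $\rho^a=\rho_0$ and $\rho_0\partial_tv^a=\Delta v^a$. The energy identity gives $v^a=0=v^0$ on $(0,\tau)$, hence $a=0$.
\end{proof}

\subsection{Weaker inhomogeneities}

\begin{proof}[Proof of Theorem~\ref{threshold}]
We first show that, if $A_0$ is small, $(G_{\gamma_0})$ holds with an absolute exponent $\gamma_0$. The constant in $(G_{\gamma_0})$ may depend on $\alpha$ and $\rho_0$.

On a mode $n\neq0$, the Cartesian components of $v$ have angular frequencies $n\pm1$, so
\begin{equation}\label{hardy}
\|\nabla v\|_2\ge(|n|-1)\|v/r\|_2 .
\end{equation}
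Thus \eqref{energy} gives the exponent $1$ on the sum of all modes $|n|\ge n_0(\alpha)$. On the mode $n=0$, we have $v_r=0$, $\eta$ is constant in time and $\frac d{dt}\|\sqrt{\rho_0}\,v\|_2\le Ct^{-2}\|\eta\|_2$. This gives the exponent $0$. Finitely many modes remain, and by conjugation we may assume $n>0$.

We use Section~\ref{complex} with $K=1$, so that $F=R\Phi$ and $\delta\le A_0$. Let $M=\frac12R(1+\xi^2)^{-1}$. If $A_0$ is small, \eqref{Ubounds} yields
\[
|\mathfrak b(\chi,\psi)|\le CA_0R\int\frac{|n\chi|\,|\psi|_*}{(1+\xi^2)^2}\le\int M|n\chi|\,|\psi|_* .
\]
From \eqref{chi}, \eqref{damping} and $|\partial_sM|\le M$, we get
\[
\frac12\partial_s\int M|n\chi|^2+\int MF|n\chi|^2\le C\int M|n\chi|^2+\int M|n\chi|\,|\psi|_* .
\]
Now $M/F=\frac12(1+\xi^{-2})$, and $\int\xi^{-2}|\psi|_*^2\le[\psi]^2$ by \eqref{hardy}. Therefore
\[
2\int M|n\chi|\,|\psi|_*\le\int MF|n\chi|^2+\tfrac12\|\psi\|_*^2+\tfrac12[\psi]^2 .
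\]
Adding \eqref{Epsi}, we see that $\langle\psi,\psi\rangle_{\rho_0}+\int M|n\chi|^2$ grows at most like $e^{Cs}$, with $C$ absolute. By \eqref{chi} and \eqref{damping}, the same is true of $\|\chi\|_2$. Lemma~\ref{holo} carries this bound to the real axis, which proves $(G_{\gamma_0})$.

Take $A_0\le\varepsilon_0$ and $\sigma=\sigma_0>\max(\gamma_0,8)$. Let $v=u-\bar u\in\X_\sigma$. Then $\rho=\rho_0+B[v]$, and the uniqueness in Proposition~\ref{green} shows that $v=\mathcal G\NL[v]$. The values of $\mathcal G$ and $\NL$ up to time $T$ depend only on their arguments up to time $T$. So Proposition~\ref{green} and \eqref{quad} hold with norms restricted to $(0,T)$, and for these norms
\[
\|v\|_{\X_\sigma}\le T^{\sigma-8}\|v\|_{\X_{2\sigma-8}}\le CT^{\sigma-8}\|v\|_{\X_\sigma}^2 .
\]
Hence $v=0$ on $(0,T)$ for small $T$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AC} J.~Aguilar and J.-M.~Combes. A class of analytic perturbations for one-body Schr\"odinger Hamiltonians. \emph{Comm. Math. Phys.} 22 (1971).

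\bibitem{ABC} D.~Albritton, E.~Bru\'e and M.~Colombo. Non-uniqueness of Leray solutions of the forced Navier-Stokes equations. \emph{Ann. of Math.} 196 (2022).

\bibitem{AGKR} D.~Albritton, J.~Guillod, M.~Korobkov and X.~Ren. Forward self-similar solutions to the 2D Navier-Stokes equations. arXiv:2601.03161.

\bibitem{Allaire} G.~Allaire. Homogenization and two-scale convergence. \emph{SIAM J. Math. Anal.} 23 (1992).

\bibitem{BN} G.~K.~Batchelor and J.~M.~Nitsche. Instability of stationary unbounded stratified fluid. \emph{J. Fluid Mech.} 227 (1991).

\bibitem{BC} T.~Binz and M.~P.~Coiculescu. Homothetic self-similar solutions to the incompressible Navier-Stokes equations. arXiv:2607.12159.

\bibitem{CIJP} M.~Cadiot, A.~Ionescu, H.~Jia and S.~Palasek. On the non-uniqueness of solutions of the axi-symmetric swirl-free Navier-Stokes equations, II. arXiv:2611.27984.

\bibitem{CS} T.~Coulhon and A.~Sikora. Gaussian heat kernel upper bounds via the Phragm\'en-Lindel\"of theorem. \emph{Proc. London Math. Soc.} 96 (2008).

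\bibitem{DM} R.~Danchin and P.~B.~Mucha. Incompressible flows with piecewise constant density. \emph{Arch. Ration. Mech. Anal.} 207 (2013).

\bibitem{GG} I.~Gallagher and Th.~Gallay. Uniqueness for the two-dimensional Navier-Stokes equation with a measure as initial vorticity. \emph{Math. Ann.} 332 (2005).

\bibitem{GGL} I.~Gallagher, Th.~Gallay and P.-L.~Lions. On the uniqueness of the solution of the two-dimensional Navier-Stokes equation with a Dirac mass as initial vorticity. \emph{Math. Nachr.} 278 (2005).

\bibitem{GW} Th.~Gallay and C.~E.~Wayne. Global stability of vortex solutions of the two-dimensional Navier-Stokes equation. \emph{Comm. Math. Phys.} 255 (2005).

\bibitem{HSWZ} T.~Hao, F.~Shao, D.~Wei and Z.~Zhang. Global well-posedness of inhomogeneous Navier-Stokes equations with bounded density. arXiv:2406.19907.

\bibitem{HQSZ} T.~Y.~Hou, X.~Qin, P.~Song and W.~Zhang. A viscous cascade construction of nonunique Leray-Hopf solutions to the unforced 3D Navier-Stokes equations. arXiv:2611.06117.

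\bibitem{HWY} T.~Y.~Hou, Y.~Wang and C.~Yang. Nonuniqueness of Leray-Hopf solutions to the unforced incompressible 3D Navier-Stokes equation. arXiv:2509.25116.

\bibitem{JS} H.~Jia and V.~\v Sver\'ak. Are the incompressible 3d Navier-Stokes equations locally ill-posed in the natural energy space? \emph{J. Funct. Anal.} 268 (2015).

\bibitem{JFC} L.~Joly, J.~Fontane and P.~Chassaing. The Rayleigh-Taylor instability of two-dimensional high-density vortices. \emph{J. Fluid Mech.} 537 (2005).

\bibitem{LSU} O.~A.~Ladyzhenskaya, V.~A.~Solonnikov and N.~N.~Ural'tseva. \emph{Linear and quasilinear equations of parabolic type}. Amer. Math. Soc., 1968.

\bibitem{Li} X.~Li. Space-time localized nonuniqueness for the inhomogeneous Navier-Stokes equations. arXiv:2610.28130.

\bibitem{Lions} P.-L.~Lions. \emph{Mathematical topics in fluid mechanics, Vol.~1: Incompressible models}. Oxford University Press, 1996.

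\bibitem{Rodrigues} L.~M.~Rodrigues. Asymptotic stability of Oseen vortices for a density-dependent incompressible viscous fluid. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 26 (2009).

\bibitem{SFMJ} D.~Sipp, D.~Fabre, S.~Michelin and L.~Jacquin. Stability of a vortex with a heavy core. \emph{J. Fluid Mech.} 526 (2005).

\bibitem{Skondric} S.~\v Skondri\'c. Inhomogeneous 2D Navier-Stokes equations: existence, uniqueness, stability, continuity in time and energy conservation of weak solutions. arXiv:2504.16638.

\bibitem{Vishik} M.~Vishik. Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Part I. arXiv:1805.09426.

\end{thebibliography}

\end{document}
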